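# Tracy–Widom corrections to all orders: the linear form conjecture and Ulam's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bornemann conjectured that, in several classical models, every finite-size correction to the Tracy–Widom law is a linear combination of derivatives of that law with rational polynomial coefficients. We prove this for the hard-to-soft edge transition with β = 1, 2, 4, for complex Wishart matrices and for the GUE. We then prove complete, unconditional expansions for the distribution and moments of the length of the longest monotone subsequence of a random permutation or involution of fixed size.

## 1. Introduction

### Notation

Let $F_\pm(s)$ be the Fredholm determinant of $1\pm\mathrm{Ai}(s+r+r')$ on $L^2(0,\infty)$. The Tracy–Widom laws are
$$F_1=F_-,\qquad F_2=F_+F_-,\qquad F_4=\tfrac12(F_++F_-);$$
see [FS]. Here $F_4$ is normalized as in [BR]. Let $\mathfrak D_j$ be the set of operators $\sum_{k=1}^j c_k(t)\,\partial_t^k$ with $c_k\in\mathbb Q[t]$.

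Let $L_n$ be the length of the longest monotone subsequence of a uniformly random object on $\{1,\dots,n\}$, in one of four models.

| model | object | subsequence | $\beta$ | $a$ | $b$ | $d$ |
|---|---|---|---|---|---|---|
| P | permutation | increasing | 2 | 0 | 2 | 0 |
| S | fixed-point-free involution | increasing | 4 | 0 | 1 | −1 |
| O | fixed-point-free involution | decreasing | 1 | 0 | 1 | 1 |
| I | involution | decreasing | 1 | 1 | 1 | 1 |

In S and O, $n$ is even. In O, $L_n$ is even, and thresholds $l$ are always taken even. In I, increasing subsequences give the same law, by Robinson–Schensted.

### Previous results

Baik, Deift and Johansson [BDJ] and Baik and Rains [BR] proved that $(L_n-2\sqrt n)/n^{1/6}$ converges to $F_\beta$, with all moments. Baik and Jenkins [BJ] and Forrester and Mays [FM] found first corrections when $n$ is replaced by a Poisson variable.

Bornemann [B1, B2] derived higher-order expansions for fixed $n$. They rest on three unproved ingredients.

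1. **De-Poissonization.** Models P, S and O assume a "tameness hypothesis" on complex zeros of generating functions. Model I is treated formally. The unconditional error bound in [B2] is $O(n^{-1/6}\sqrt{\log n})$.
2. **The linear form conjecture.** The $j$-th Poissonized correction should lie in $\mathfrak D_{2j}F_\beta$. This was verified for finitely many $j$ when β = 2, and proved only for $j=1$ when β = 1, 4.
3. **Tail bounds** on the remainders, which are needed for moments.

For the GUE and complex Wishart matrices, Bornemann [B3] verified the linear form for finitely many orders. Expansions are known to exist to all orders for the β = 2 hard-to-soft transition (Yao and Zhang [YZ]) and for the GUE and more general unitary ensembles (Liu, Mao and Zhang [LMZ]). The latter paper gives the linear form of the first correction.

In work on Chen's log-concavity conjecture, Xia [X] recently carried out quantitative de-Poissonization in model P without tameness. He uses a unitary-integral bound and the two-constants theorem. Step 2 of Section 4 uses the same interpolation device, and his bound could replace our Lemma 8 in model P.

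### New results

**Theorem 1.** In each model there are operators $\mathcal A_j\in\mathfrak D_j$ such that, for all $M\ge2$ and $K\ge0$, uniformly in the integer $l$,
$$
\mathbb P(L_n\le l)=F_\beta(t)+\sum_{j=2}^{M-1}n^{-j/6}\mathcal A_jF_\beta(t)+O\!\left(\frac{n^{-M/6}}{(1+|t|)^K}\right),\qquad t=\frac{l+d-2\sqrt n}{n^{1/6}}.
$$
We have $\mathcal A_2=-\frac{t^2}{60}\partial_t-\frac6{5b}\partial_t^2$. In models P, S and O, $\mathcal A_j=0$ for odd $j$.

**Corollary 2.** In each model, every moment of $L_n$ has a complete expansion in powers of $n^{-1/6}$. For permutations, with $m_k=\int t^k\,dF_2$,
$$
\mathbb E L_n=2\sqrt n+m_1n^{1/6}+\frac12+\frac{m_2}{60}n^{-1/6}+O(n^{-1/2}),
$$
$$
\operatorname{Var}L_n=(m_2-m_1^2)n^{1/3}+\frac{m_3-m_1m_2}{30}-\frac{67}{60}+O(n^{-1/3}).
$$

Next, let $B_{\nu,x}$ be the operator with kernel $J_\nu(2\sqrt{yy'})$ on $L^2(0,x)$, and put
$$D_\pm=\det(1\pm B_{\nu,x}),\qquad D_1=D_-,\qquad D_2=D_+D_-,\qquad D_4=\tfrac12(D_++D_-).$$
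The functions $D_\beta(\nu,x)$ are the hard-edge gap probabilities [DF]. The following is the linear form conjecture of [B1, B2].

**Theorem 3.** For β = 1, 2, 4 there are $\mathcal B_{\beta,j}\in\mathfrak D_{2j}$, with $\mathcal B_{1,j}=\mathcal B_{4,j}$, such that for every $M$, uniformly for $|t|\le(\log x)^2$ as $x\to\infty$,
$$
D_\beta(2x+tx^{1/3},x)=F_\beta(t)+\sum_{j=1}^{M-1}x^{-2j/3}\mathcal B_{\beta,j}F_\beta(t)+O(x^{-2M/3}).
$$

Theorem 9 in Section 5 proves the conjecture for complex Wishart matrices and the GUE. We bypass the tameness hypothesis rather than prove it. We do not treat finite real or quaternionic matrices.

### The idea

Filipuk and Van Assche [FVA] study hypergeometric weights by combining two facts. A rational Pearson equation for the weight gives ladder relations, and an exponential parameter in the weight is a Toda time. Together these express the recurrence coefficients through one function and its derivatives.

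Ulam's problem belongs to their family: up to an elementary factor, its generating function is the Hankel determinant of the confluent weight $c^k/k!^2$. Two similar facts hold for the weight $e^{u^3/3-su}$ that governs the scaling limit. Its Pearson equation lowers every power sum in a multiple integral, and the Toda time $s$ turns the lowest power sum into $-\partial_s$.

In this form the lowering relations are loop equations, or Virasoro constraints, a standard device (see [ASvM]). The key point is that here they are linear and do not depend on the number of integration variables. They therefore pass to the whole Fredholm series.

## 2. The closure theorem

For a function $W$ on a contour in $\operatorname{Re}u>0$, let $H_s[W]$ be the operator on $L^2(0,\infty)$ with kernel
$$\int W(u)\,e^{-u(s+r+r')}\,\frac{du}{2\pi i}.$$
Unless stated otherwise, the contour is an upward vertical line. Since $H_s[W]$ is an integral of rank-one operators, its trace norm satisfies
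$$
\|H_s[W]\|_1\le\frac1{4\pi}\int\frac{|W(u)e^{-su}|}{\operatorname{Re}u}\,|du|.\tag{1}
$$
Put $w(u)=e^{u^3/3}$, so that $H_s[w]$ has kernel $\mathrm{Ai}(s+r+r')$. We have $|w(\sigma+i\omega)|=e^{\sigma^3/3-\sigma\omega^2}$. Hence, for a polynomial $Q$, the operator $H_s[Qw]$ does not depend on the line and is entire in $s$ in trace norm.

Let $R$ be $\mathbb Q$ or $\mathbb Q[\theta]$. Consider a formal series
$$
V(u)=\frac{u^3}3+\sum_{j\ge1}\delta^jv_j(u),\qquad v_j\in uR[u],\quad\deg v_j\le j+3,\tag{2}
$$
and put $\widetilde V(u)=-V(-u)$. Then $e^V$ is $w$ times a formal series with polynomial coefficients. So $H_s[e^V]$ is a formal series of trace-class operators. Determinants of such series are defined by truncating and taking Taylor coefficients in $\delta$.

**Theorem 4.** There are operators $\mathcal D_j\in R\otimes\mathfrak D_j$, acting in $s$ and independent of $\zeta\in\mathbb C$, such that

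(i) $\displaystyle\det\big(1-\zeta H_s[e^V]H_s[e^{\widetilde V}]\big)=\Big(1+\sum_{j\ge1}\delta^j\mathcal D_j\Big)\det\big(1-\zeta H_s[w]^2\big)$.

If $V$ is odd in $u$, there are also $\mathcal D'_j\in R\otimes\mathfrak D_j$, independent of $\zeta$, such that

(ii) $\displaystyle\det\big(1+\zeta H_s[e^V]\big)=\Big(1+\sum_{j\ge1}\delta^j\mathcal D'_j\Big)\det\big(1+\zeta H_s[w]\big)$.

**Proof.** Each $\delta$-coefficient is entire in $(s,\zeta)$. It therefore suffices to treat the coefficient of $\zeta^N$, with operators independent of $N$.

*Step 1: multiple integrals.* Insert the contour integrals into the Fredholm series and use $\int_0^\infty e^{-(u+v)r}dr=1/(u+v)$. The coefficients of $\zeta^N$ in (i) and (ii) are, respectively,
$$
\frac{(-1)^N}{N!^2}\int\det\Big[\frac1{u_i+u'_j}\Big]^2\prod_{i=1}^Ne^{V(u_i)+\widetilde V(u'_i)-s(u_i+u'_i)}\frac{du_i\,du'_i}{(2\pi i)^2},
$$
$$
\frac1{N!}\int\det\Big[\frac1{u_i+u_j}\Big]\prod_{i=1}^Ne^{V(u_i)-su_i}\frac{du_i}{2\pi i}.
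$$
In case (i), put $z=(u_1,\dots,u_N,-u'_1,\dots,-u'_N)$. Give the first $N$ variables charge $e_i=1$ and the others charge $e_i=-1$. Put $p_k=\sum e_iz_i^k$, so that $p_0=0$. In case (ii), put $z=u$ and $p_k=\sum z_i^k$, and use only odd $k$ as generators.

By Cauchy's determinant formula, the integrand at $\delta=0$ is a constant multiple of $e^{p_3/3-sp_1}\Pi$, where
$$
\text{(i)}\quad\Pi=\prod_{i<j}(z_i-z_j)^{2e_ie_j},\qquad
\text{(ii)}\quad\Pi=\prod_i\frac1{z_i}\prod_{i<j}\Big(\frac{z_i-z_j}{z_i+z_j}\Big)^2.
$$
Let $\langle Q\rangle$ denote this integral with a polynomial $Q$ in the generators inserted. Then
$$\langle p_1^k\rangle=(-\partial_s)^k\langle1\rangle.\tag{3}$$
The full coefficient of $\zeta^N$ is $\langle\exp\sum_j\delta^jv_j[p]\rangle$, where $v_j[p]$ arises from $v_j$ by replacing $u^k$ with $p_k$.

*Step 2: lowering relations.* The integrands are smooth on the contours and have Gaussian decay. So the integral of
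$$\sum_i\partial_{z_i}\big(z_i^{m+1}Q\,e^{p_3/3-sp_1}\Pi\big)$$
vanishes. Take $m\ge-1$ in case (i), and $m\ge0$ even in case (ii).

In case (i),
$$
\Pi^{-1}\sum_i\partial_{z_i}(z_i^{m+1}\Pi)=(m+1)\sum_iz_i^m+\sum_{i\ne j}e_ie_j\frac{z_i^{m+1}-z_j^{m+1}}{z_i-z_j}=\sum_{k=0}^mp_kp_{m-k}.
$$
In case (ii), the same expression equals
$$
m\sum_iz_i^m+\sum_{i\ne j}\left(\frac{z_i^{m+1}-z_j^{m+1}}{z_i-z_j}-\frac{z_i^{m+1}+z_j^{m+1}}{z_i+z_j}\right)=2\sum_{\substack{0<k<m\\k\text{ odd}}}p_kp_{m-k}.
$$
Indeed, the bracket is $2\sum_{k\text{ odd}}z_i^kz_j^{m-k}$, and the first term supplies the diagonal $i=j$.

Put $\gamma=1$ in case (i) and $\gamma=2$ in case (ii). We obtain
$$
\langle p_{m+3}Q\rangle=\Big\langle s\,p_{m+1}Q-\gamma\sum_{0<k<m}p_kp_{m-k}Q-\sum_{k\ge1}k\,p_{k+m}\frac{\partial Q}{\partial p_k}\Big\rangle,\tag{4}
$$
where $k$ is odd in case (ii). This relation does not involve $N$. It also holds for $N=0$, where all $p_k$ vanish.

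*Step 3: reduction.* Give $p_k$ degree $k$. Relation (4) replaces any monomial containing a generator other than $p_1$ by monomials of smaller degree. It never produces a constant monomial. By induction and (3), every nonconstant monomial $Q$ satisfies $\langle Q\rangle=\mathcal D_Q\langle1\rangle$. Here $\mathcal D_Q$ has coefficients in $\mathbb Z[s]$, has no term of order zero, and is independent of $N$.

To bound its order, give $p_k$ the weight $\max(1,k-3)$. Relation (4) does not increase total weight. Indeed, $p_{m+3}$ has weight $\max(1,m)$. This is at least the weight of $p_{m+1}$, at least that of $p_kp_{m-k}$, and at least the increase caused by replacing $p_k$ with $p_{k+m}$. So the order of $\mathcal D_Q$ is at most the weight of $Q$.

By (2), every term of $v_j[p]$ has weight at most $j$. The same is then true of the coefficient of $\delta^j$ in the exponential. ∎

For example, (4) gives $\langle p_3\rangle=s\langle p_1\rangle$ and
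$$\langle p_5\rangle=-(s^2\partial_s+\gamma\,\partial_s^2)\langle1\rangle.\tag{5}$$

## 3. The hard-to-soft edge transition

We need expansions on a growing range of $s$. The following bound keeps the errors small there.

**Lemma 5.** Let $A$ and $B$ be trace class, with $B$ a self-adjoint contraction. Then
$$|\det(1+B+A)|\le\exp\big(\operatorname{tr}B-\tfrac14\|B\|_2^2+4\|A\|_1\big).$$

**Proof.** By finite-rank compression we may assume finite dimension. Put $T=\max(1+B,\frac14)$, by functional calculus. On $[-1,1]$ we have $\max(1+\lambda,\frac14)\le e^{\lambda-\lambda^2/4}$. Hence $\det T\le\exp(\operatorname{tr}B-\frac14\|B\|_2^2)$.

Now $T^{-1}(1+B+A)$ is a contraction plus $T^{-1}A$. Hadamard's inequality, in a basis of right singular vectors of $T^{-1}A$, bounds the modulus of its determinant by $\prod_i(1+s_i(T^{-1}A))\le e^{4\|A\|_1}$. ∎

**Lemma 6.** There are $c,C>0$ such that, for real $s$ and $\|A\|_1\le2$,
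$$|\det(1\pm H_s[w]+A)|\le Ce^{-c\max(-s,0)}.\tag{6}$$
Moreover, $F_\beta(s)-\mathbf 1_{s>0}$ and each derivative $F_\beta^{(k)}(s)$, $k\ge1$, decay exponentially as $|s|\to\infty$.

**Proof.** The operator $H_s[w]$ is a compression of the self-adjoint unitary Airy transform, so it is a self-adjoint contraction. Its trace $\frac12\int_s^\infty\mathrm{Ai}$ is bounded. For $s<0$,
$$\|H_s[w]\|_2^2=\int_s^\infty(y-s)\mathrm{Ai}(y)^2dy\ge|s|\int_0^\infty\mathrm{Ai}^2.$$
Lemma 5 gives (6). By Cauchy's estimates, each Fréchet derivative in $A$ satisfies a bound of the same form on $\|A\|_1\le1$.

By (1) on the line $\operatorname{Re}u=1/(1+|s|)$, the norms $\|\partial_s^kH_s[w]\|_1$ grow at most polynomially. The line $\operatorname{Re}u=1$ shows that they are $O(e^{-s})$. The chain rule finishes the proof. ∎

Now define $h$ and $s$ by
$$h=(\nu/2)^{-2/3},\qquad 2x=\nu e^{-hs/2}.\tag{7}$$

**Proposition 7.** There are $\mathcal G_{\beta,j}\in\mathfrak D_{2j}$, with $\mathcal G_{1,j}=\mathcal G_{4,j}$, such that for every $M$, uniformly for real $|s|\le(\log\nu)^3$ as $\nu\to\infty$,
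$$
D_\beta(\nu,x)=F_\beta(s)+\sum_{j=1}^{M-1}h^j\mathcal G_{\beta,j}F_\beta(s)+O\big(h^M(\log\nu)^{C_M}\big).
$$
Here $\mathcal G_{\beta,1}=-\frac1{10}(s^2\partial_s+\gamma\partial_s^2)$, with $\gamma=1$ for β = 2 and $\gamma=2$ otherwise.

**Proof.** *Step 1: contour representation.* The substitution $y=xe^{-hr}$ makes $B_{\nu,x}$ unitarily equivalent to the operator with kernel $\varphi(s+r+r')$, where
$$\varphi(s)=\tfrac h2\,\nu e^{-hs/2}J_\nu(\nu e^{-hs/2}).$$
Put $\lambda=\nu/2=h^{-3/2}$. The Mellin transform of $J_\nu$ [DLMF, 10.22.43] gives
$$
W(u):=\int_{\mathbb R}\varphi(s)e^{us}ds=\lambda^{2u/h}\,\frac{\Gamma(\lambda+\frac12-u/h)}{\Gamma(\lambda+\frac12+u/h)}.
$$
The integral converges absolutely for $\frac12<2\operatorname{Re}u/h<\nu+1$. We use the line $u=\sigma+i\omega$ with $\sigma=(\log\nu)^{-3}$. By (9) below, $W$ is integrable on it. Fourier inversion then gives $D_\pm=\det(1\pm H_s[W])$.

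*Step 2: estimates on $W$.* Let $\psi=\Gamma'/\Gamma$. Stirling's series gives, uniformly for $|\operatorname{Re}v|\le1$,
$$
\psi(\lambda+\tfrac12+v/h)-\log\lambda\sim\log(1+\sqrt h\,v)+\sum_{k\ge1}q_kh^{3k}(1+\sqrt h\,v)^{-2k},\qquad q_k\in\mathbb Q.\tag{8}
$$
Call the left side $\Psi(v)$. Since $|\Gamma(\bar z)|=|\Gamma(z)|$,
$$\log|W(\sigma+i\omega)|=-\frac1h\int_{-\sigma}^{\sigma}\operatorname{Re}\Psi(v+i\omega)\,dv.$$
Pair $v$ with $-v$ and use $|(1+i\sqrt h\,\omega)^2-hv^2|\ge(1-h)(1+h\omega^2)$. This gives
$$|W(\sigma+i\omega)|\le C(1+h\omega^2)^{-\sigma/h}.\tag{9}$$

We also have $\log W(u)=-h^{-1}\int_{-u}^u\Psi(v)\,dv$. When (8) is expanded and integrated, the odd powers of $\sqrt h$ cancel. We obtain the formal series
$$V(u)=\frac{u^3}3+h\,\frac{u^5}{10}+h^2\Big(\frac{u^7}{21}-\frac u{12}\Big)+\cdots.$$
Its $h^j$-coefficient is an odd rational polynomial of degree at most $2j+3$. So $V$ has the form (2) with $\delta=\sqrt h$, and $\widetilde V=V$.

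Write $e^V=w\sum_jh^jQ_j$. For $|\omega|\le h^{-1/6}$, the quantity $h(1+|u|)^5$ is small, and Taylor's theorem gives
$$W(u)=w(u)\Big(\sum_{j<M}h^jQ_j(u)+O\big(h^M(1+|u|)^{5M}\big)\Big).$$
Over $|\omega|>h^{-1/6}$, the integrals of $|W|$ and $|Q_jw|$ are smaller than every power of $h$, by (9) and Gaussian decay. Since $|e^{-su}|\le e$, inequality (1) gives
$$
\Big\|H_s[W]-\sum_{j<M}h^jH_s[Q_jw]\Big\|_1\le Ch^M\sigma^{-C},\qquad\|H_s[Q_jw]\|_1\le C\sigma^{-C}\quad(j<M),
$$
with $C$ depending on $M$.

*Step 3: determinants.* By (6) and Cauchy's estimate, replacing $H_s[W]$ by the truncated sum changes $D_\pm$ by $O(h^M\sigma^{-C})$. Again by (6), the function
$$z\mapsto\det\Big(1\pm\sum_{j<M}z^jH_s[Q_jw]\Big)$$
is uniformly bounded on a disc $|z|\le c\sigma^C$. Its Taylor remainder of order $M$ at $z=h$ is therefore $O(h^M\sigma^{-CM})$.

Theorem 4(ii) identifies the Taylor coefficients, with the same operators for both signs. This proves the cases β = 1, 4. For β = 2, multiply the two expansions, whose coefficients are bounded by Lemma 6, and apply Theorem 4(i). The formula for $\mathcal G_{\beta,1}$ follows from (5). ∎

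### Change of variables

Let $\rho\to\infty$, $\varepsilon=\rho^{-1/3}$ and $a\in\{0,1\}$. Put
$$\nu=2\rho+t\rho^{1/3}-a,\qquad x=\rho e^{\xi/\rho},\qquad\kappa=\frac\nu{2\rho}=1+\tfrac12\varepsilon^2(t-a\varepsilon).$$
Then (7) becomes
$$
h=\varepsilon^2\kappa^{-2/3},\qquad s=2\kappa^{2/3}(\varepsilon^{-2}\log\kappa-\varepsilon\xi)=t-\varepsilon(a+2\xi)+\varepsilon^2\frac{t^2}{12}+\cdots.\tag{10}
$$
Both are power series in $\varepsilon$ with coefficients in $\mathbb Q[t,\xi]$.

Insert them into Proposition 7 and expand about $s=t$. Each extra derivative carries at least one factor $\varepsilon$, and Lemma 6 controls the remainders. Write $F=F_\beta$. For every $J$, uniformly for real $|t|,|\xi|\le4(\log\rho)^2$,
$$
D_\beta(\nu,x)=F(t)+\sum_{j=1}^{J-1}\varepsilon^jf_j(t,\xi)+O(\varepsilon^{J-1}),\qquad f_j=\sum_{k=1}^jc_{jk}(t,\xi)F^{(k)}(t),\tag{11}
$$
with $c_{jk}\in\mathbb Q[t,\xi]$. One power of $\varepsilon$ has absorbed the logarithms. In particular,
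$$
f_1=-(a+2\xi)F',\qquad f_2=-\frac{t^2}{60}F'+\Big(\frac{(a+2\xi)^2}2-\frac\gamma{10}\Big)F''.\tag{12}
$$

**Proof of Theorem 3.** Take $a=\xi=0$ and $J=2M+1$. The series (10) are then even in $\varepsilon$, and each $f_j(t,0)$ is bounded by Lemma 6. ∎

## 4. Fixed size

Put $Z(x)=\exp(ax+bx^2/2)=\sum_nZ_nx^{bn}$, and define the entire function
$$P_l(x)=Z(x)^{-1}\sum_nZ_n\,\mathbb P(L_n\le l)\,x^{bn},$$
with $L_0=0$. We use the following known identity, valid in all four models for $l\ge1$ and $x>0$:
$$P_l(x)=D_\beta(l+d-a,\,x).\tag{13}$$
It combines work of Gessel, Forrester–Hughes, Rains, Baik–Rains, Borodin–Forrester, Forrester–Mays and Bornemann with the determinant formulas of [DF]. See [B1, §1] for model P and [B2, §§1–3] for the others.

### A bound on the circle

We realize $P_l(\rho)$ by random points in the unit square.

- In P, take a Poisson process of intensity $\rho^2$.
- In S, O and I, take such a process above the diagonal, together with its mirror image.
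- In I, add an independent homogeneous Poisson process on the diagonal, with total mean $\rho$.

Let $\mathcal N$ be the number of points, and $L$ the length of the longest chain in the direction given in the table. Then $\mathbb P(\mathcal N=n)=Z_n\rho^{bn}/Z(\rho)$. Given $\mathcal N=n$, the induced permutation is uniform in its class. Hence
$$
\chi(\vartheta):=\frac{Z(\rho e^{i\vartheta})P_l(\rho e^{i\vartheta})}{Z(\rho)}=\mathbb E\big[e^{ib\vartheta\mathcal N}\mathbf 1_{L\le l}\big].
$$
Put $\vartheta_0=\pi/2$ if $a=0$, and $\vartheta_0=\pi$ if $a=1$.

**Lemma 8.** There are absolute constants $c,C>0$ such that
$$|\chi(\vartheta)|\le e^{-c\rho^2\vartheta^2}+Ce^{-c\rho}$$
for $|\vartheta|\le\vartheta_0$ and all $l$, including $l=\infty$.

**Proof.** We may assume $\rho$ is large. Let $\eta=10^{-4}$, and let $\Omega$ be the union of two $\eta\times\eta$ corner squares. For increasing chains use the corners $(0,1)$ and $(1,0)$. For decreasing chains use $(0,0)$ and $(1,1)$. Let $L'$ be the length of the longest chain avoiding $\Omega$. We claim that $\mathbb P(L\ne L')\le Ce^{-c\rho}$.

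A chain meeting $\Omega$ lies in the union of two boundary strips of width $\eta$. In one strip, on one side of the diagonal, the expected number of chains of length $k$ is at most
$$(\eta\rho^2)^k/k!^2\le(e\sqrt\eta\,\rho/k)^{2k}.$$
For $k=\lceil0.03\rho\rceil$ this is exponentially small. Diagonal points occur only in model I, where a chain contains at most one of them. So, outside an event of probability $Ce^{-c\rho}$, every chain meeting $\Omega$ has length at most $0.12\rho+1$.

The square $[\frac14,\frac12]\times[\frac12,\frac34]$ lies above the diagonal and avoids $\Omega$. Place $\lfloor\rho/4\rfloor$ squares of side $1/\rho$ in it, in monotone position. They are occupied independently, each with probability $1-e^{-1}>\frac12$. So $L'\ge\rho/8$ outside an event of probability $Ce^{-c\rho}$. Since $1/8>0.12$, the claim follows.

The set $\Omega$ is symmetric about the diagonal, so the configurations inside and outside it are independent. If $\mathcal N_\Omega$ counts the points in $\Omega$, it follows that
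$$|\chi(\vartheta)|\le|\mathbb Ee^{ib\vartheta\mathcal N_\Omega}|+Ce^{-c\rho}.$$
Finally, $b\mathcal N_\Omega=2X+Y$, where $X$ and $Y$ are independent Poisson variables with means $b\eta^2\rho^2$ and $2a\eta\rho$. Therefore
$$|\mathbb Ee^{ib\vartheta\mathcal N_\Omega}|=\exp\big(-2b\eta^2\rho^2\sin^2\vartheta-2a\eta\rho(1-\cos\vartheta)\big),$$
which gives the lemma. ∎

### Proof of Theorem 1

Put $\rho=\sqrt n$, so that $\varepsilon=n^{-1/6}$. The order $\nu=l+d-a$ in (13) equals $2\rho+t\rho^{1/3}-a$, as in (10). Fix $A>0$. Until Step 4, assume $|t|\le(\log n)^2$.

*Step 1: localization.* Put
$$f(\xi)=P_l(\rho e^{\xi/\rho}),\qquad g(\xi)=e^{-b\rho\xi}\,Z(\rho e^{\xi/\rho})/Z(\rho).$$
Cauchy's formula for the coefficient of $x^{bn}$ gives
$$
\mathbb P(L_n\le l)=\frac{\int g(iy)f(iy)\,dy}{\int g(iy)\,dy},\tag{14}
$$
with both integrals over $|y|\le\rho\vartheta_0$. When $a=0$, half the circle suffices, because $Z$ and $P_l$ are even functions and $bn$ is even.

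Put $Y=\sqrt{B\log n}$. By Lemma 8, we can choose $B>A$ so that $|y|>Y$ contributes $O(n^{-A})$ to each integral.

*Step 2: from real to imaginary $\xi$.* Consider the entire function
$$E(\xi)=f(\xi)-F(t)-\sum_{j=1}^{J-1}\varepsilon^jf_j(t,\xi).$$
By (11) and (13), $E=O(\varepsilon^{J-1})$ on $[-2Y,2Y]$.

On the disc $|\xi|\le2Y$, the point $x=\rho e^{\xi/\rho}$ satisfies $|\operatorname{Im}x|\le3Y$ and $\operatorname{Re}x\ge\rho/2$. Hence
$$
|f(\xi)|\le\frac{Z(|x|)}{|Z(x)|}=\exp\big(b(\operatorname{Im}x)^2+a(|x|-\operatorname{Re}x)\big)\le Cn^{18B}.
$$
The subtracted terms are bounded on this disc, so $E=O(n^{18B})$ there.

In either half-disc, the diameter has harmonic measure at least $1/3$ at each point $iy$ with $|y|\le Y$. The two-constants theorem gives
$$E(iy)=O\big(\varepsilon^{(J-1)/3}n^{18B}\big),\qquad|y|\le Y.$$
Since $B$ does not depend on $J$, we can choose $J>6A$ so that this is $O(n^{-A})$.

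*Step 3: Gaussian integration.* For $\xi=iy$ with $|y|\le Y$, Taylor expansion gives
$$g(\xi)=e^{b\xi^2+a\xi}\Big(1+\sum_{k=1}^{J-1}\varepsilon^{3k}g_k(\xi)+O(\varepsilon^J)\Big),\qquad g_k\in\mathbb Q[\xi].$$
Insert the expansions of $f$ and $g$ into (14). Extending the Gaussian integrals to $\mathbb R$ costs $O(n^{-A})$. The denominator tends to $\sqrt{\pi/b}\,e^{-a^2/4b}\ne0$.

Let $\Lambda$ denote normalized integration against $e^{b\xi^2+a\xi}$ on the imaginary axis. Its moments $\Lambda(\xi^k)=e^{a^2/4b}\,\partial_a^ke^{-a^2/4b}$ are rational. We obtain
$$\mathbb P(L_n\le l)=F(t)+\sum_{j=1}^{J-1}\varepsilon^j\mathcal A_jF(t)+O(n^{-A}),\tag{15}$$
where the operators are read off from the formal identity
$$
\sum_{j\ge1}\varepsilon^j\mathcal A_jF=\frac{\Lambda\big((1+\sum_k\varepsilon^{3k}g_k)\sum_j\varepsilon^jf_j\big)}{\Lambda\big(1+\sum_k\varepsilon^{3k}g_k\big)}.
$$
By (11), $\mathcal A_j\in\mathfrak D_j$.

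In all four models, $\Lambda(a+2\xi)=0$, $\Lambda((a+2\xi)^2)=-2/b$ and $\gamma=2/b$. So (12) gives $\mathcal A_1=0$ and the stated $\mathcal A_2$. If $a=0$, then (10), $g$ and $\Lambda$ are invariant under $(\varepsilon,\xi)\mapsto(-\varepsilon,-\xi)$, and the odd terms vanish.

*Step 4: tails.* Consider the outermost allowed values of $l$ with $|t|\le(\log n)^2$. At these values and beyond, Lemma 6 shows that the main terms of (15) are within $O(n^{-A})$ of $\mathbf 1_{t>0}$. The left side of (15) is monotone in $l$ and lies in $[0,1]$. So (15) holds for all $l$.

Take $A=M/6+K$. For $0\le l\le n$ we have $|t|=O(n)$, so the error in (15) has the required size. The terms with $j\ge M$ also have that size, by Lemma 6. For all other $l$, the probability equals $\mathbf 1_{t>0}$ and $|t|\ge cn^{1/3}$, so Lemma 6 suffices. ∎

### Proof of Corollary 2

Let $\Phi=F+\sum_{j=2}^{M-1}\varepsilon^j\mathcal A_jF$ and $T=\varepsilon(L_n+d-2\sqrt n)$. The variable $T$ lives on a lattice of spacing $\Delta$, where $\Delta=2\varepsilon$ in model O and $\Delta=\varepsilon$ otherwise. Theorem 1 with $K=k+2$ gives
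$$\mathbb ET^k=\sum_tt^k\big(\Phi(t)-\Phi(t-\Delta)\big)+O(\varepsilon^{M-1}),$$
summed over that lattice.

By Lemma 6, $\Phi'$ is a Schwartz function, uniformly in $\varepsilon$. Poisson summation therefore replaces the sum by an integral, with an error smaller than every power of $\varepsilon$:
$$\mathbb ET^k=\int_0^1\!\!\int_{\mathbb R}(t+\Delta u)^k\,\Phi'(t)\,dt\,du+O(\varepsilon^{M-1}).$$
This is the complete expansion. In model P, integration by parts gives
$$\int t\,(\mathcal A_2F)'\,dt=\frac{m_2}{60},\qquad\int t^2(\mathcal A_2F)'\,dt=\frac{m_3}{30}-\frac65.$$
The uniform variable $u$ adds $\frac12$ to the mean of $L_n$ and $\frac1{12}$ to its variance. The stated formulas follow. ∎

## 5. Complex Wishart matrices and the GUE

Let $X$ be an $n_1\times n_2$ matrix, $n_1\le n_2$, with independent standard complex Gaussian entries. Put
$$
\mu=(\sqrt{n_1}+\sqrt{n_2})^2,\quad\delta=(n_1^{-1/2}+n_2^{-1/2})^{2/3},\quad\sigma=\sqrt{\mu\delta},\quad\theta=\sqrt{n_2/\mu},\quad\tau=4\theta(1-\theta).
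$$
Let $\mathcal N(s)$ count the eigenvalues of $XX^*$ above $\mu+\sigma s$. Put $F_2(s;\zeta)=\det(1-\zeta H_s[w]^2)$.

**Theorem 9.** There are $\mathcal W_j\in\mathbb Q[\tau]\otimes\mathfrak D_{2j}$, independent of $\zeta$, such that for every $M$,
$$
\mathbb E(1-\zeta)^{\mathcal N(s)}=F_2(s;\zeta)+\sum_{j=1}^{M-1}\delta^{2j}\,\mathcal W_jF_2(s;\zeta)+O(\delta^{2M}).
$$
This holds uniformly for $n_2\ge n_1\to\infty$, $s$ bounded below and $\zeta$ bounded. It also holds for the $n\times n$ GUE with density proportional to $e^{-\operatorname{tr}G^2/2}$, where $\mu=2\sqrt n$, $\sigma=n^{-1/6}$, $\delta=n^{-1/3}$ and $\tau=0$.

The case $\zeta=1$ is the law of the largest eigenvalue. Derivatives at $\zeta=1$ give the law of the $k$-th largest.

**Proof.** *Step 1: factorization.* By [BBP, Proposition 2.1], the eigenvalues of $XX^*$ are determinantal with kernel
$$
\frac1{(2\pi i)^2}\oint\!\!\oint e^{-xu+yv}\Big(\frac uv\Big)^{n_2}\Big(\frac{1-v}{1-u}\Big)^{n_1}\frac{du\,dv}{u-v}.
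$$
Here $u$ circles $1$ clockwise, $v$ circles $0$ counterclockwise, and $\operatorname{Re}v<\operatorname{Re}u$.

Put $\theta'=1-\theta$ and substitute
$$u=\theta+z/\sigma,\qquad v=\theta-z'/\sigma,\qquad x=\mu+\sigma(s+r),\qquad y=\mu+\sigma(s+r').$$
The factor $e^{-\theta(x-y)}$ does not affect the Fredholm series. Removing it gives
$$\mathbb E(1-\zeta)^{\mathcal N(s)}=\det\big(1-\zeta H_s[e^V]H_s[e^{\widetilde V}]\big),$$
where
$$
V(z)=\frac{\log(1+\theta'\delta z)}{\theta'^2\delta^3}-\frac{\log(1-\theta\delta z)}{\theta^2\delta^3}-\frac z{\theta\theta'\delta^2},\qquad
V'(z)=\frac{z^2}{(1-\theta\delta z)(1+\theta'\delta z)}.
$$
The Taylor series of $V$ has the form (2) with $R=\mathbb Q[\theta]$, and $\widetilde V$ is $V$ with $\theta$ and $\theta'$ exchanged.

For $e^V$ we use the clockwise circle through $z=1$ centred at $1/(\theta\delta)$. For $e^{\widetilde V}$ we exchange $\theta$ and $\theta'$. The following estimates are uniform in $\theta\in(0,1)$, so they apply to both factors.

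*Step 2: expansion.* On the circle put $q=|z|^2-1\ge0$. Then
$$\operatorname{Re}z=1+\tfrac12\theta\delta q,\qquad|1+\theta'\delta z|^2=(1+\theta'\delta)^2+\theta'\delta^2q.$$
Using $\log(1+y)\le y$, we get for $\delta<1$
$$\operatorname{Re}V(z)-V(1)\le\frac q{2\theta'\delta}\big((1+\theta'\delta)^{-2}-1\big)\le-\frac q4.$$
Also $V(1)=O(1)$ as $\delta\to0$. By (1), the part $|z|>\delta^{-1/5}$ contributes less than every power of $\delta$ in trace norm.

On the remaining arc, $1\le\operatorname{Re}z\le2$ and $|w(z)|\le Ce^{-(\operatorname{Im}z)^2}$. Writing $e^V=w\sum_j\delta^jQ_j$ formally, we have on this arc
$$e^{V(z)}=w(z)\Big(\sum_{j<J}\delta^jQ_j(z)+O(\delta^J|z|^{4J})\Big).$$
For each $Q_jw$, the Gaussian bound lets us replace the arc by the line $\operatorname{Re}z=1$, again with an error smaller than every power of $\delta$.

So the formal series of $H_s[e^V]$ and $H_s[e^{\widetilde V}]$ are uniform asymptotic expansions in trace norm. Theorem 4(i) identifies the resulting expansion of the determinant.

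*Step 3: symmetries.* Each of the maps $\delta\mapsto-\delta$ and $\theta\mapsto1-\theta$ exchanges $V$ and $\widetilde V$. Since $\det(1-\zeta AB)=\det(1-\zeta BA)$, both maps preserve the formal determinant. Hence the odd terms vanish. We may also symmetrize $\mathcal D_{2j}$ under $\theta\mapsto1-\theta$, which makes its coefficients polynomials in $s$ and $\tau$.

Finally, let $n_2\to\infty$ with $n_1=n$ fixed. By the central limit theorem, $(XX^*-n_2)/\sqrt{n_2}$ converges in law to the GUE. The expansion is uniform in $n_2$, so it passes to the limit. ∎

As a check, (4) gives $\langle p_4^2\rangle=-4s\langle p_3\rangle-4\langle p_5\rangle$. Together with (5), this yields
$$\mathcal W_1=\frac{1-2\tau}{20}\,s^2\partial_s+\frac{\tau-3}{40}\,\partial_s^2.$$
At $\tau=0$ this is the known first GUE correction [B3, LMZ]. Likewise, $\mathcal A_2$ agrees with the conditional formulas of [B1, B2].
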